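\documentclass{article}
\usepackage{a4wide}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}

\def\R{\mathbb{R}}
\def\Sp{\mathbb{S}}
\def\H{\mathcal{H}}
\def\K{\mathcal{K}}
\def\X{\mathcal{X}}
\def\D{\mathcal{D}}
\def\e{\varepsilon}
\def\ut{\underline{\theta}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cof}{cof}

\begin{document}

\title{Lines of Principal Action in Planar Michell Trusses}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider Michell's problem of finding the lightest planar structure of bars which carries a given load. Its convex relaxation always has a solution, but this solution is only a matrix-valued measure. Bouchitt\'e, Gangbo and Seppecher asked whether the optimum is reached by a superposition of curves of bounded curvature. We show that this is true for point loads, and more generally when the support of the load has zero length, and that it is false for some loads carried by a convex arc. For every load we obtain an optimal structure which, outside the support of the load, consists of two orthogonal families of curves. Their curvature is at most the inverse of the distance to this support. The curves are found by lifting the tensile and compressive parts of the stress to the roto-translation space.
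\end{abstract}

\section{Introduction}

It has been known since Michell~\cite{Michell} that the lightest truss carrying a given system of forces need not be a finite union of bars. Already for three parallel forces in the plane, optimizing sequences develop circular arcs with a continuum of spokes. Many more explicit solutions have been found since then~\cite{Hemp,LSG}. They consist of a family of curves in tension and an orthogonal family in compression, the \textit{lines of principal action}. Their geometry is that of the Hencky nets of plane plasticity~\cite{Hencky,StrangKohn}.

Existence is restored by minimizing a convex functional of the stress, seen as a matrix-valued measure~\cite{StrangKohn,BGS}. This relaxed problem has also been derived from optimal design in linear elasticity~\cite{Olbermann,BIR}. However, it no longer refers to any curve. Bouchitt\'e, Gangbo and Seppecher~\cite{BGS} therefore proposed a formulation whose unknown is a measure on $C^{1,1}$ curves, gave optimality conditions for it, and left open the existence of a minimizer. The difficulty is that the volume of a structure controls neither the number of its curves nor their curvature.

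Some related problems are better understood. Point loads which can be carried in pure tension are carried by finitely many straight bars~\cite{Milton,BMMS}. For grillages, which are loaded transversally, optimal structures made of straight beams were obtained by Bo{\l}botowski and Bouchitt\'e~\cite{BB}, who also review the truss problem. Yang~\cite{Yang} studies the orthogonality of bars at unloaded joints, and conjectures that fans occur only where forces are applied. We are not aware of any earlier existence result for lines of principal action under general point loads.

\smallskip

We answer the planar question with an idea of Chambolle and Pock~\cite{CP}, introduced for image regularization. They lift a family of curves to a vector measure on the roto-translation space $\R^2\times\Sp^1$. Curvature energies become convex functions of this measure and pass to weak limits, after which Smirnov's theorem~\cite{Smirnov} gives back curves. In~\cite{CP} the lifted field is divergence free and its first angular moment is prescribed. Here the second moment is prescribed and the field has sources. Equilibrium then takes a simple form: the sources of one family are the curvature of the other, turned by a right angle. In other words, a bent line emits lines of the other family on its concave side. We show that these can neither stop nor cross before they reach the load, and this bounds the curvature.

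Three other ingredients have classical origins. The estimate of Section~\ref{sec:smooth} is modelled on the $H^1$ regularity of the stress in perfect plasticity~\cite{BF,FS}. The modification of tension webs through their Airy function is in the spirit of~\cite{Milton,BMMS}. Lemma~\ref{lem:jacobi} is a non-smooth version of Hencky's second theorem.

\smallskip

Section~\ref{sec:pb} states the problem and the results. In Section~\ref{sec:prop} we prove the basic estimate and construct the lifting. Sections~\ref{sec:proof} and~\ref{sec:finite} contain the proofs of Theorems~\ref{th:main} and~\ref{th:finite}. Two technical tools are in the Appendix.

\section{The problem}\label{sec:pb}

We write $x^\perp=(-x_2,x_1)$ and $\ut=(\cos\theta,\sin\theta)$. A \textit{rigid motion} is a field $a+cx^\perp$. A \textit{load} is a compactly supported $\R^2$-valued measure $F\neq0$ on $\R^2$ which vanishes on rigid motions. A \textit{stress} is a finite measure $\sigma$ on $\R^2$ with values in the symmetric matrices. Diagonalizing its density gives the splitting $\sigma=\sigma^+-\sigma^-$ into tensile and compressive parts, with $\sigma^\pm\ge0$. The relaxed Michell problem is
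\begin{equation}\label{eq:M}
m(F)=\min\Big\{\int\tr(\sigma^++\sigma^-)\,:\,-\Div\sigma=F\Big\}.
\end{equation}

Curves $\gamma:[0,\ell]\to\R^2$ are parameterized by arclength, with $0<\ell<\infty$. We denote by $\tau=\ut$ the tangent and by $n=\tau^\perp$ the normal, so that the curvature is $\dot\theta$. A unit tension along $\gamma$ is the stress $\sigma_\gamma=\gamma_\#(\tau\otimes\tau\,ds)$. If $\tau$ has bounded variation,
\begin{equation}\label{eq:divcurve}
\Div\sigma_\gamma=\gamma_\#(D\tau)+\tau(0+)\delta_{\gamma(0)}-\tau(\ell-)\delta_{\gamma(\ell)}.
\end{equation}
The question is whether there are measures $\mu^\pm\ge0$ on simple $C^{1,1}$ curves such that
\begin{equation}\label{eq:Q}
-\Div\Big(\int\sigma_\gamma\,d\mu^+-\int\sigma_\gamma\,d\mu^-\Big)=F,
\qquad \int\ell(\gamma)\,d(\mu^++\mu^-)=m(F).
\end{equation}
In~\eqref{eq:Q} we only ask the volume to be finite. The total mass of the measures is the subject of Theorem~\ref{th:finite}.

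\begin{theorem}\label{th:main}
Let $F$ be a load and $U=\R^2\setminus\spt F$. There are a solution $\sigma$ of~\eqref{eq:M} and measures $\mu^\pm$, carried by two families of simple $C^{1,1}$ curves in $U$, such that $\sigma^\pm=\int\sigma_\gamma\,d\mu^\pm$ in $U$ and:
\begin{itemize}
\item[(i)] almost everywhere along each curve,
\begin{equation}\label{eq:bound}
|\dot\theta(s)|\le\frac1{\dist(\gamma(s),\spt F)}\,;
\end{equation}
\item[(ii)] curves of different families meet only at right angles;
\item[(iii)] there is a function $\omega$ on the union of all the curves such that $\omega\mp2\theta$ is constant along each curve of $\mu^\pm$ (Hencky's relations).
\end{itemize}
If $\H^1(\spt F)=0$, in particular for finitely many point forces, then $\mu^\pm$ solve~\eqref{eq:Q}.
\end{theorem}

\begin{theorem}\label{th:finite}
If $\spt F$ is finite, the same stress also satisfies $\sigma^\pm=\int\sigma_\gamma\,d\bar\mu^\pm$ with finite measures $\bar\mu^\pm$. Their curves, which may now reach $\spt F$, have an absolutely continuous tangent, obey~\eqref{eq:bound}, and satisfy $\int\!\int|\dot\theta|\,ds\,d\bar\mu^\pm<\infty$.
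\end{theorem}

\begin{remark}
Equality holds in~\eqref{eq:bound} on the circular arcs of Michell's three-force structure. The assumption $\H^1(\spt F)=0$ cannot be relaxed to $\H^1(\spt F)<\infty$, see Proposition~\ref{prop:counter}. We do not prove that the curvature stays bounded up to a point load, and we do not treat restricted design domains or higher dimensions.
\end{remark}

\section{Some properties of optimal stresses}\label{sec:prop}

\subsection{The dual problem}

We recall the duality of~\cite{BGS}. Let $e(u)$ be the symmetrized gradient, and $\K$ the set of continuous $u:\R^2\to\R^2$ with $-I\le e(u)\le I$. These fields satisfy
\begin{equation}\label{eq:twopoint}
|(u(x)-u(y))\cdot(x-y)|\le|x-y|^2.
\end{equation}
By the Korn and Morrey inequalities in $L^4$, on each ball of radius $R$ they are within $CR$ of a rigid motion. For the same reason, modulo rigid motions, they are bounded by $C(1+|x|^2)$ and form a compact set for local uniform convergence.

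If $-\Div\sigma=F$ and $w$ is smooth with $e(w)$ bounded, then
\begin{equation}\label{eq:work}
\int e(w):d\sigma=\langle F,w\rangle.
\end{equation}
To see this, subtract from $w$ the rigid motion associated with $B_{2R}$, cut off between $B_R$ and $B_{2R}$, and let $R\to\infty$. By the Hahn--Banach theorem, the minimum in~\eqref{eq:M} is attained and equals the supremum of $\langle F,w\rangle$ over $\K\cap C_c^\infty$. Hence there is $u\in\K$ with $\langle F,u\rangle=m(F)$, and we fix it from now on.

Let $p_t$ be the heat kernel and set
\[
u_t=p_t*u,\qquad E_t^\pm=I\mp e(u_t),\qquad \omega_t=\tfrac12\operatorname{curl}u_t .
\]
Then $E_t^\pm\ge0$, $E_t^++E_t^-=2I$, and $\partial_au_t=e(u_t)a+\omega_ta^\perp$. Let $E=I\mp e(u)$ and let $a,b$ be unit vectors. We have $|Ea|^2\le2\,a\cdot Ea$. H\"older's inequality for the measure $p_t\,dx$, with the bounds on $\nabla p_t/p_t$ in $L^2$ and $L^4$, gives
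\begin{equation}\label{eq:heat}
|(\partial_bE_t)a|\le Ct^{-1/2}(a\cdot E_ta)^{1/2},\qquad
|a\cdot(\partial_bE_t)a|\le Ct^{-1/2}(a\cdot E_ta)^{3/4}.
\end{equation}

The rescaled fields $u^{x,r}(y)=r^{-1}(u(x+ry)-u(x))-\omega_{r^2}(x)y^\perp$ belong to $\K$. They vanish at $0$, and so does $\operatorname{curl}(p_1*u^{x,r})$. They therefore form a relatively compact family.

\begin{lemma}\label{lem:blowup}
Assume that $|x_j'-x_j|\le r_j$, $a_j\to a$ with $|a|=1$, and $a_j\cdot E^\pm_{r_j^2}(x_j')a_j\to0$. Then every limit of $u^{x_j,r_j}$ has the form $\bar u(y)=\pm y+\psi(y\cdot a^\perp)a^\perp$.
\end{lemma}

\begin{proof}
Take $a=e_1$ and $v=y\mp\bar u$. The matrix $e(v)$ is nonnegative and a Gaussian average of $e_{11}(v)$ vanishes, so $e_{11}(v)=e_{12}(v)=0$. Hence $v_1=\phi(y_2)$ and $\partial_1v_2=-\phi'(y_2)$. Then $\partial_1(\partial_2v_2)=-\phi''(y_2)$, and since $\partial_2v_2$ is bounded, $\phi''=0$. This gives the stated form up to a rigid motion, which the normalization removes.
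\end{proof}

\subsection{Approximation by smooth displacements}\label{sec:smooth}

Let $\sigma$ solve~\eqref{eq:M} and $U=\R^2\setminus\spt F$. Consider the nonnegative measure
\[
\D_t=E_t^+:\sigma^++E_t^-:\sigma^-=\tr(\sigma^++\sigma^-)-e(u_t):\sigma .
\]
We have $\Delta u_t=2\Div e(u_t)-\nabla\Div u_t$, so $|\partial_tu_t|\le Ct^{-1/2}$. By~\eqref{eq:work},
\begin{equation}\label{eq:global}
\D_t(\R^2)=\langle F,u-u_t\rangle\le C\sqrt t .
\end{equation}
Away from the load the rate is better.

\begin{proposition}\label{prop:estimate}
For every compact $K\subset U$ one has $\D_t(K)\le C_Kt$. Moreover, in $U$, the distribution $G:=\Div\sigma^+=\Div\sigma^-$ is a Radon measure.
\end{proposition}

\begin{proof}
Let $\varphi\in C_c^\infty(U)$ and $q(t)=\int\varphi^2d\D_t$, so that $q(0+)=0$. Observe that
\[
(\partial_ie(u_t))\sigma=-(\partial_iE_t^+)\sigma^+-(\partial_iE_t^-)\sigma^- .
\]
Applying~\eqref{eq:heat} to the eigenvectors of $\sigma^\pm$, and then the Cauchy--Schwarz inequality, we find
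\begin{equation}\label{eq:CS}
\int|\varphi|\,\big|(\partial_ie(u_t))\sigma\big|\le C\sqrt{q(t)/t}.
\end{equation}
We test $\Div\sigma=0$ first with $\varphi^2\Delta u_t$ and then with $\Div u_t\,\nabla\varphi^2$. This gives
\[
q'(t)=\int\Delta u_t\otimes\nabla\varphi^2:d\sigma
=2\int\Div e(u_t)\otimes\nabla\varphi^2:d\sigma+\int\Div u_t\,D^2\varphi^2:d\sigma .
\]
Hence $q'\le C\sqrt{q/t}+C$. The function $\bar q(t)=\sup_{s\le t}q(s)$ then satisfies $\bar q\le C\sqrt{t\bar q}+Ct$, so $\bar q\le Ct$.

Next, $E_t^-\sigma=2\sigma^+-E_t^+\sigma^+-E_t^-\sigma^-$ tends to $2\sigma^+$, by~\eqref{eq:global}. Its divergence in $U$ is $\sum_i(\partial_ie(u_t))\sigma e_i$, whose mass is locally bounded by~\eqref{eq:CS}. The second claim follows.
\end{proof}

\subsection{Lifting of a tensile stress}

Let $\Pi:\R^2\times\Sp^1\to\R^2$ be the projection. A \textit{lifting} of a stress $S\ge0$ over $U$ is a Radon measure $T=(\ut\rho,T^\theta)$ on $U\times\Sp^1$, with values in $\R^2\times\R$, such that
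\[
\rho\ge0,\qquad \Pi_\#(\ut\otimes\ut\,\rho)=S\ \text{ in }U,\qquad \Div T\text{ is a Radon measure}.
\]
The mass of $T^\theta$ is the total absolute curvature of~\cite{CP}.

Recall that $\cof D^2\psi$ is divergence free for every function $\psi$. We call $S$ \textit{maximal} if there is no continuous, compactly supported $\psi\ge0$, other than $0$, with $S+\cof D^2\psi\ge0$.

\begin{proposition}\label{prop:lift}
Let $S\ge0$ be a stress whose divergence in an open set $U$ is a Radon measure $G$. There is a maximal stress $S'\ge0$, with $\Div S'=\Div S$ in $\R^2$ and $\int\tr S'=\int\tr S$, which has a lifting over $U$ such that
\begin{equation}\label{eq:liftbound}
\Pi_\#\big(|T^\theta|+|\Div T|\big)\le4|G|.
\end{equation}
\end{proposition}

\begin{proof}
By~\eqref{eq:work} with $w=x$, applied to their difference, two stresses with the same divergence have the same total trace. So the set $\mathcal C$ of nonnegative stresses with divergence $\Div S$ is weakly compact and loses no mass at infinity. The linear functional
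\[
\Theta(S)=\int\frac{x^\perp\otimes x^\perp}{(1+|x|)^2}:dS
\]
thus has a maximum on $\mathcal C$, and we may assume that it is reached at $S$. For compactly supported $\psi$, two integrations by parts give
\[
\Theta(\cof D^2\psi)=\int\frac{6\,\psi}{(1+|x|)^4}\,dx .
\]
Hence every maximizer of $\Theta$ on $\mathcal C$ is maximal.

Call \textit{web} a finite nonnegative combination of stresses $\sigma_\gamma$ of segments. By Appendix~\ref{app:webs} there are webs $S_j\to S$, with convergence of the masses, such that $|\Div S_j|$ tends weakly in $U$ to a measure bounded by $|G|$. The webs with the same nodes and the same divergence as $S_j$ form a compact polytope. Let $S_j'$ maximize $\Theta$ on it. Any weak limit $S'$ of $S'_j$ lies in $\mathcal C$, so again no mass is lost, and $S'$ maximizes $\Theta$.

We claim that the bars of $S_j'$ ending at a given node $x_0$ lie in a closed half-plane with $x_0$ on its boundary. Otherwise $x_0$ is interior to the convex hull $P$ of their other endpoints. Let $\psi$ be the pyramid with base $P$ and apex above $x_0$, extended by zero. Then $\cof D^2\psi$ is a combination of segments. The coefficients are positive on the sides of $P$, and negative only on bars of $S_j'$ issued from $x_0$. Adding a small multiple of it to $S_j'$ increases $\Theta$, a contradiction.

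We now lift each bar of force $f$ to two segments in $\R^2\times\Sp^1$, one for each orientation, with weight $f/2$. Consider a node $x_0$ whose bars have forces $f_i$ and outgoing directions $\theta_i$. The divergence of $S'_j$ at $x_0$ is $g=\sum f_i\ut_i$. The divergence of the lifted field above $x_0$ is $\frac12\sum f_i(\delta_{\theta_i}-\delta_{\theta_i+\pi})$.

Let $\theta_0$ and $\theta_0+\pi$ be the directions of the boundary of the half-plane. Let $\phi_i\in[0,\pi/2]$ be the angle from $\theta_i$ to the nearer one. We add vertical segments which carry each Dirac mass through this angle. All the bars lie on one side, so $\sum f_i\sin\phi_i\le|g|$, and the added mass is at most $\sum f_i\phi_i\le\frac\pi2|g|$. With signs recording which direction was chosen, the remaining divergence has mass
\[
\Big|\sum\pm f_i\Big|\le|g\cdot\ut_0|+\sum f_i(1-\cos\phi_i)\le2|g| .
\]
We have built a lifting of $S_j'$ which satisfies~\eqref{eq:liftbound} with $\Div S_j$ in place of $G$. The constraints on a lifting are linear and the left-hand side of~\eqref{eq:liftbound} is lower semicontinuous. A weak limit is therefore the required lifting of $S'$.
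\end{proof}

We apply Proposition~\ref{prop:lift} to both parts of an optimal stress. The new pair $S'^\pm$ carries $F$ and has total trace $m(F)$. Hence $S'^+-S'^-$ is optimal, and $S'^\pm$ are its tensile and compressive parts. \textit{From now on $\sigma$ denotes this new solution.} Proposition~\ref{prop:estimate} applies to it, with the same $G$.

Maximality prevents crossings. Let $\X$ be the separable metric space of curves whose constant speed parameterization on $[0,1]$ is in $W^{2,1}$, with the distance of $W^{2,1}$.

\begin{lemma}\label{lem:cross}
Let $S$ be maximal, and let $\lambda$ be a finite measure on $\X$ with $\int\sigma_\beta\,d\lambda\le S$. Then two curves of $\spt\lambda$ cannot meet transversally at a point interior to both.
\end{lemma}

\begin{proof}
Suppose they do. Take affine coordinates centered at that point, with the two tangents as axes. For small $r$, each $\beta$ in a small neighborhood $O_1$ of the first curve contains a graph $x_2=f(x_1)$, $|x_1|\le r$, with bounded slope and $|f|+|\hat f|\le r/8$. Here $\hat f''=|f''|$ and $\hat f(0)=\hat f'(0)=0$. The function $a_\beta=|x_2-f(x_1)|-\hat f(x_1)$ is locally concave off the graph, so $\cof D^2a_\beta\le C\sigma_\beta$ on $Q=(-r,r)^2$.

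Let $a$ be the $\lambda$-average of $a_\beta$ over $O_1$, and define $b$ in the same way from the second curve. On $Q$ we have $\cof D^2(a+b)\le CS$, and $a+b$ is within $r/4$ of $|x_1|+|x_2|$. Thus $\psi=(r/2-a-b)_+$ is nonzero and compactly supported in $Q$. By mollification, it satisfies $\cof D^2\psi\ge-CS$. This contradicts maximality.
\end{proof}

\subsection{A load without smooth lines}

\begin{proposition}\label{prop:counter}
Let $g\in C^1([0,1])$ have a strictly increasing singular derivative, and let $\gamma$ be its graph. For $F=-\Div\sigma_\gamma$, the only solution of~\eqref{eq:M} is $\sigma_\gamma$, and~\eqref{eq:Q} has no solution.
\end{proposition}

\begin{proof}
By~\eqref{eq:work} with $w=x$, the solutions of~\eqref{eq:M} are the nonnegative stresses $S$ which carry $F$. Let $P$ be the convex hull of $\gamma$. We use in~\eqref{eq:work} the fields $w=\phi(a\cdot x)a$, with $\phi$ nondecreasing and $w=0$ on $P$. They show that $a\cdot Sa=0$ on each open half-plane with normal $a$ which misses $P$. Hence $\spt S\subset P$.

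It follows that $S-\sigma_\gamma=\cof D^2\psi$ for some $\psi\in W^{1,1}$ which vanishes outside $P$. On almost every vertical half-line going up from $\gamma$, the function $\psi$ is convex, and it vanishes at the endpoint and near infinity. So $\psi=0$. The curves of a solution of~\eqref{eq:Q} would then be arcs of $\gamma$, and no such arc is $C^{1,1}$.
\end{proof}

\section{Proof of Theorem~\ref{th:main}}\label{sec:proof}

Changing the signs of $F$, $\sigma$ and $u$ exchanges tension and compression. We use this symmetry without further mention.

\subsection{Control of a single curve}

For $x\in U$ let
\[
V^\pm(x)=\{a\in\R^2: E_t^\pm(x)a\to0\text{ as }t\to0\}.
\]
These two subspaces are orthogonal, since $E_t^++E_t^-=2I$. Let $Z$ be the set where both are nontrivial. It is the Borel set where $e(u_t)$ converges to a matrix with eigenvalues $1$ and $-1$. We write $\omega(x)=\lim_{t\to0}\omega_t(x)$ wherever the limit exists.

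A \textit{tension line} (upper signs) or \textit{compression line} (lower signs) is a curve of $\X$ contained in $U$, along which $E_t^\pm\tau\to0$ and $\omega_t\to\omega$ uniformly, and $\omega\mp2\theta$ is constant. Along such a line,
\begin{equation}\label{eq:du}
\frac{d}{ds}u(\gamma(s))=\pm\tau+\omega n .
\end{equation}

\begin{lemma}\label{lem:line}
Let $\mu$ be a finite measure on curves with $\tau\in BV$, all contained in a compact set $K\subset U$. Assume that $\int\sigma_\gamma\,d\mu\le\sigma^+$. Then for $\mu$-a.e.\ $\gamma$:
\begin{itemize}
\item[(a)] at every point of $\gamma$, endpoints included, the one-sided tangents belong to $V^+$;
\item[(b)] if $\gamma_\#|D\tau|$ is concentrated on $Z$, then $\gamma$ consists of finitely many tension lines, separated by jumps of $\tau$ to $-\tau$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $E_t=E_t^+$ and $I_t(\gamma)=\int_0^\ell\tau\cdot E_t(\gamma)\tau\,ds$. By Proposition~\ref{prop:estimate}, $\int I_t\,d\mu\le Ct$. So $t^{-2/3}I_t(\gamma)$ is summable over dyadic $t\le1$ for a.e.\ $\gamma$. Using that $p_t\le2p_{t'}$ for $t\le t'\le2t$, and Fatou's lemma, we obtain for a.e.\ $\gamma$
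\begin{equation}\label{eq:It}
I_t(\gamma)=o(t^{2/3}),\qquad\liminf_{t\to0}I_t(\gamma)/t<\infty .
\end{equation}
Every parameter interval of length $t^{2/3}$ thus contains a point where $|E_t\tau|=o(1)$. On such an interval $E_t$ oscillates by at most $Ct^{1/6}$. This proves (a). It also shows that $E_t\tau\to0$ uniformly on arcs where $\tau$ is continuous.

On $Z$ the space $V^+$ has dimension one. In case (b), the jumps of $\tau$ are therefore reversals, and there are finitely many. Between two of them $\theta$ is continuous and of bounded variation. For every unit vector $a$ one has the compatibility relation
\begin{equation}\label{eq:compat}
\partial_a\omega_t=a\cdot(\partial_{a^\perp}E_t)a-a^\perp\cdot(\partial_aE_t)a .
\end{equation}
It gives the following identity between measures along the curve:
\[
D(\omega_t+n\cdot E_t\tau)=(n\cdot E_tn-\tau\cdot E_t\tau)\,D\theta+\tau\cdot(\partial_nE_t)\tau\,ds .
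\]
By~\eqref{eq:heat} and~\eqref{eq:It}, the last term has mass at most $Ct^{-1/2}\ell^{1/4}I_t^{3/4}\to0$. On $Z$, the bounded coefficient of $D\theta$ tends to $2$. Hence $\omega_t-2\theta-c_t\to0$ uniformly, for some constants $c_t$. These converge, as one sees by integrating $\frac d{ds}u_t(\gamma)=\tau-E_t\tau+\omega_tn$ over a short arc.

Finally, \eqref{eq:compat} and~\eqref{eq:heat} give $\int|\partial_\tau\omega_t|^2ds\le CI_t/t$. So $\omega$, and with it $\theta$, is in $H^1$.
\end{proof}

\subsection{Decomposition of the stress}

We use the decompositions recalled in Appendix~\ref{app:smirnov}. A \textit{cutoff} is a function $\chi\in C_c^\infty(U;[0,1])$. The words \textit{even} and \textit{odd} refer to the map $\theta\mapsto\theta+\pi$. We let $R(x,\theta)=(x,\theta+\pi/2)$.

\begin{proposition}\label{prop:dec}
The stresses $\sigma^\pm$ have liftings $T^\pm=(\ut,\kappa^\pm)\rho^\pm$ over $U$, with $\rho^\pm$ even and $\kappa^\pm\in L^1_{loc}(\rho^\pm)$ odd, such that
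\begin{equation}\label{eq:balance}
\Div T^\pm=R_\#(\kappa^\mp\rho^\mp).
\end{equation}
For every cutoff $\chi$, almost every curve in a decomposition of $\chi T^+$ (resp.\ $\chi T^-$) is the lift $(\gamma,\theta)$ of a tension (resp.\ compression) line, with $\dot\theta=\kappa^\pm(\gamma,\theta)$.
\end{proposition}

\begin{proof}
We start with the liftings of Proposition~\ref{prop:lift}. We split them by a locally finite partition of unity made of cutoffs, and decompose each piece. Almost every resulting curve $\Gamma=(x,\theta)$ satisfies $\dot x\in\R_+\ut$. As in~\cite{CP}, its projection is either a point or, after reparameterization, a curve $\gamma$ with tangent $\ut$ and $\gamma_\#|D\tau|\le x_\#|\dot\theta|$. The projected curves represent $\sigma^\pm$ in $U$. Their total weight and total curvature are locally finite.

By~\eqref{eq:divcurve} and Lemma~\ref{lem:line}(a), $\Div\sigma^\pm$ is concentrated on $\{V^\pm\neq0\}$. Both divergences equal $G$, so \textit{$G$ is concentrated on $Z$}. By~\eqref{eq:liftbound}, the vertical components and the divergences of the liftings are concentrated on $Z\times\Sp^1$. Hence $x_\#|\dot\theta|$ is concentrated on $Z$ for a.e.\ $\Gamma$, and Lemma~\ref{lem:line}(b) applies.

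Replace each $\Gamma$ by the lifts of the finitely many lines which form its projection. This changes the divergence of $\Gamma$ only by Dirac masses on its vertical pieces, which lie above $Z$. Their number is controlled by $1+\int|\dot\theta|$. We then average over both orientations of each line. The result is a pair of liftings $T^\pm=(\ut,\kappa^\pm)\rho^\pm$ with the stated parities. The measures $\kappa^\pm\rho^\pm$ and $\nu^\pm=\Div T^\pm$ are odd, and are concentrated on $\{x\in Z,\ \ut\in V^\pm(x)\}$.

Testing $\nu^\pm$ with functions $\phi(x)\cdot\ut$ gives
\[
G=\Pi_\#\big(\ut\,\nu^++\ut^\perp\kappa^+\rho^+\big)=\Pi_\#\big(\ut\,\nu^-+\ut^\perp\kappa^-\rho^-\big).
\]
Projecting on $V^+(x)$, we get $\Pi_\#(\ut\,\nu^+)=\Pi_\#(\ut\,R_\#(\kappa^-\rho^-))$. Both $\nu^+$ and $R_\#(\kappa^-\rho^-)$ are odd and live on the same two antipodal points of each fiber. They are therefore equal, which is~\eqref{eq:balance}.

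In a decomposition of $\chi T^\pm$ the curves are tangent to $(\ut,\kappa^\pm)$. So their projections have an absolutely continuous angle with derivative $\kappa^\pm$. This derivative vanishes outside $Z$, and Lemma~\ref{lem:line}(b) gives the last assertion.
\end{proof}

\subsection{Neighboring lines}

Let $\beta:[0,\ell]\to U$ be a tension line, with frame $(\tau,n)$ and constant $\eta=\omega-2\theta$. We set $z(x)=3x-u(x)$ and
\[
N(s,y)=\big(z(\beta(s)+y\,n(s))-z(\beta(s))\big)\cdot n(s).
\]
By~\eqref{eq:twopoint}, $N(s,\cdot)$ is increasing, with slopes in $[2,4]$. We have, uniformly in $s$ as $d\to0$,
\begin{equation}\label{eq:expansion}
z(\beta+d)-z(\beta)+\omega d^\perp=2(d\cdot\tau)\tau+N(s,d\cdot n)\,n+o(|d|).
\end{equation}
Indeed, Lemma~\ref{lem:blowup} applies with $x_j=x_j'=\beta(s_j)$ and $r_j=|d_j|$, for any sequences $s_j$ and $d_j\to0$. The rescaled left-hand side then has limits of the form $2y-\psi(y\cdot n)n$.

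We say that $\beta$ \textit{leaves} a compression line $\gamma$ \textit{at $s_0$ with curvature $k$} if $\beta(0)=\gamma(s_0)$, $\theta(0)=\theta_\gamma(s_0)+\pi/2$, and $\theta_\gamma$ has derivative $k>0$ at the interior parameter $s_0$.

\begin{lemma}\label{lem:jacobi}
In this situation, let $\beta_j\to\beta$ in $\X$ be tension lines with $\beta_j(0)=\gamma(s_0-h_j)$, where $0\neq h_j\to0$. Their angles being chosen close to $\theta$, their constants satisfy
\begin{equation}\label{eq:eta}
\eta_j-\eta=4kh_j+o(h_j).
\end{equation}
Over each compact interval of $(0,\ell)$, for large $j$, the corresponding arc of $\beta_j$ is a continuous graph $\beta(s)+y_j(s)n(s)$, and uniformly in $s$,
\begin{equation}\label{eq:jacobi}
N(s,y_j(s))=4h_j(1-ks)+o(h_j).
\end{equation}
\end{lemma}

\begin{proof}
We work on $[0,\ell']$ with $\ell'<\ell$. Let $d=\beta_j-\beta$, $\alpha=\theta_j-\theta$, $h=h_j$ and $\delta=\max|d|$. Since $d\to0$ in $W^{2,1}$, an integration by parts gives
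\begin{equation}\label{eq:alpha}
\int\alpha^2\le C\int|\dot d|^2\le C\delta\big(2\|\dot d\|_\infty+\|\ddot d\|_1\big)=o(\delta).
\end{equation}
Both lines start orthogonally to $\gamma$. So $d(0)=hn+o(h)$, which implies $h=O(\delta)$, and $\alpha(0)=-kh+o(h)$. As $\omega+2\theta_\gamma$ is constant on $\gamma$, we find $\eta_j-\eta=-4\alpha(0)$. This proves~\eqref{eq:eta}.

Let $W=z(\beta_j)-z(\beta)+\omega(\beta)d^\perp$. By~\eqref{eq:du} on $\gamma$, $W(0)=4hn+o(h)$. By~\eqref{eq:du} and Hencky's relation on the two tension lines,
\[
\dot W=2\dot d-(2\alpha+\eta_j-\eta)\,n_j+2\dot\theta\,d^\perp .
\]
Therefore
\[
\frac d{ds}(W\cdot n)=-(\eta_j-\eta)\cos\alpha+2(\sin\alpha-\alpha\cos\alpha)+\dot\theta\,(2d-W)\cdot\tau .
\]
The last two terms are $o(\delta)$ in $L^1$, by~\eqref{eq:alpha} and~\eqref{eq:expansion}. Integrating, and using~\eqref{eq:expansion} once more,
\[
N(s,d\cdot n)=4h(1-ks)+o(\delta).
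\]
In particular $|d\cdot n|\le C|h|+o(\delta)$. Since $\frac d{ds}(d\cdot\tau)=\cos\alpha-1+\dot\theta\,d\cdot n$, the same bound holds for $d\cdot\tau$. Hence $\delta=O(h)$. The graph representation follows from the $C^1$ convergence, which also gives $y_j=d\cdot n+o(\delta)$.
\end{proof}

\subsection{Conclusion: proof of Theorem~\ref{th:main}}

\begin{proposition}\label{prop:noend}
Let $\chi$ be a cutoff equal to $1$ on an open set $A$, and let $\lambda$ be the open part of a decomposition of $\chi T^+$. Then $\lambda$-a.e.\ line $\beta$ with $\beta(0)\in A$ satisfies
\[
k:=\kappa^-(\beta(0),\theta(0)-\pi/2)>0,\qquad k\,\ell\le1,\qquad\beta(\ell)\notin A .
\]
\end{proposition}

\begin{proof}
We view $\lambda$ as a measure on $\X$. Let $\mathcal S\subset\spt\lambda$ be a Borel set of full measure made of tension lines. If two lines of $\mathcal S$ meet at an interior point, they share the value of $\omega$ there, and they are tangent by Lemma~\ref{lem:cross}. So we have the following property.
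\begin{itemize}
\item[($*$)] Two lines of $\mathcal S$ which meet at an interior point, with angles $\theta$ differing by less than $\pi$, have the same constant $\eta$.
\end{itemize}

We first find neighbors. Disintegrate the restriction of $\lambda$ to $\{\beta(0)\in A\}$ with respect to $p=(\beta(0),\theta(0))$. This gives probabilities $\lambda_p$ on the lines of $\mathcal S$ issued from $p$; we set $\lambda_p=0$ for exceptional $p$. By~\eqref{eq:balance}, the law of $p$ is $R_\#((\kappa^-)_+\rho^-)$, restricted to $A\times\Sp^1$. If $\mu$ decomposes $\chi T^-$, this law is, above $A$, the image of $(\dot\theta_\gamma)_+\,ds\,d\mu(\gamma)$ under
\[
p_\gamma(s)=(\gamma(s),\theta_\gamma(s)+\pi/2).
\]
Let $O$ range over a countable base of $\X$. For each $\gamma$, almost every $s$ is a density point of all those sets $\{s':\lambda_{p_\gamma(s')}(O)>0\}$ which contain it. Also, $\lambda_p$-a.e.\ line lies in $\spt\lambda_p$.

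It follows that almost every $\beta$ starting in $A$ leaves some compression line $\gamma$ at some $s_0$ with curvature $k$. Moreover, by a diagonal argument, for any sequence $0\neq\bar h_j\to0$ there are lines $\beta_j\in\mathcal S$ as in Lemma~\ref{lem:jacobi}, with $h_j/\bar h_j\to1$. As $\Div T^+$ is odd, the same holds, after reversing all orientations, for almost every $\beta$ which ends in $A$.

Suppose that $k\ell>1$. By~\eqref{eq:jacobi}, $y_j$ changes sign for large $j$, so $\beta_j$ meets $\beta$. This contradicts ($*$) and~\eqref{eq:eta}.

Suppose now that $\beta$ also ends in $A$. The reversed line then leaves a compression line with some curvature $k'>0$, and $k'\ell\le1$. Apply Lemma~\ref{lem:jacobi} to the reversed line, with parameter $-h_j'$. We obtain lines $\beta_j'\in\mathcal S$ which, in the original orientation, satisfy
\[
N(s,y_j'(s))=4h_j'\big(1-k'(\ell-s)\big)+o(h_j'),\qquad\eta_j'-\eta=-4k'h_j'+o(h_j').
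\]
We choose $h_j,h_j'>0$ such that $h_j(1-k\ell/2)$ and $h_j'(1-k'\ell/2)$ have ratio tending to $1$. Then
\[
N(s,y_j(s))-N(s,y_j'(s))=4(kh_j+k'h_j')(\ell/2-s)+o(h_j).
\]
This changes sign, and $N(s,\cdot)$ is strictly increasing. So $\beta_j$ meets $\beta_j'$. But $\eta_j>\eta>\eta_j'$, which again contradicts ($*$).
\end{proof}

Theorem~\ref{th:main} now follows. Let $A$ be open with compact closure in $U$. By Proposition~\ref{prop:noend}, almost every line of $\lambda$ issued from a point $x\in A$ satisfies $\dist(x,\partial A)\le\ell\le1/k$. Since the law of the initial data is $R_\#((\kappa^-)_+\rho^-)$, we get $\kappa^-\le1/\dist(x,\partial A)$, $\rho^-$-a.e.\ above $A$. We let $A$ increase to $U$. By oddness and symmetry,
\begin{equation}\label{eq:kappa}
|\kappa^\pm(x,\theta)|\le\frac1{\dist(x,\spt F)}\qquad\rho^\pm\text{-a.e.}
\end{equation}
Take a locally finite partition of unity made of cutoffs $\chi_i$, and decompose each $\chi_iT^\pm$. By Proposition~\ref{prop:dec} and~\eqref{eq:kappa}, this represents $\sigma^\pm$ in $U$ by $C^{1,1}$ lines satisfying (i). Cutting them into short arcs makes them simple. Properties (ii) and (iii) follow from the definition of lines and the orthogonality of $V^+$ and $V^-$.

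Finally, each row of $\sigma$ is a vector measure whose divergence is a finite measure. By Smirnov's theorem it is a superposition of rectifiable curves, so it vanishes on $\H^1$-negligible sets. If $\H^1(\spt F)=0$, the representation therefore holds in all of $\R^2$, and this is~\eqref{eq:Q}.\qed

\section{Proof of Theorem~\ref{th:finite}}\label{sec:finite}

We must show that $\int|\kappa^\pm|\,d\rho^\pm<\infty$. By~\eqref{eq:kappa} it is enough to work near one point of $\spt F$, which we take as the origin. Let $M(r)=\int_{|x|\le r}\tr(\sigma^++\sigma^-)$. Let $r_0$ be so small that $B_{4r_0}$ contains no other point of $\spt F$. For $r<r_0$ we use $A=\{r<|x|<r_0\}$ and a standard cutoff $\chi$ supported in $\{r/2\le|x|\le2r_0\}$. By~\eqref{eq:balance} and~\eqref{eq:kappa},
\begin{equation}\label{eq:ends}
|\Div(\chi T^\pm)|(\{|x|\le r\})\le C\frac{M(r)}r,\qquad
|\Div(\chi T^\pm)|(\{|x|\ge r_0\})\le C\frac{M(2r_0)}{r_0}.
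\end{equation}

\textit{First case: $\liminf_{r\to0}M(r)/r<\infty$.} By Proposition~\ref{prop:noend}, the lines which start in $A$ end outside $A$. Their total weight is $\frac12\int_{A\times\Sp^1}|\kappa^\mp|\,d\rho^\mp$. By~\eqref{eq:ends} it stays bounded along a sequence $r\to0$, as required.

\smallskip

\textit{Second case: $M(r)/r\to\infty$.} By~\eqref{eq:global}, $\D_{r^2}(\R^2)=o(M(r))$. So there are points $x_r'\in\overline B_r$, unit vectors $a_r$ and signs such that $a_r\cdot E^\pm_{r^2}(x_r')a_r\to0$. By Lemma~\ref{lem:blowup}, each limit $\bar u$ of $u^{0,r}$ satisfies $\bar u(y)\cdot a=\pm y\cdot a$ for some unit vector $a$.

Consider arcs of lines obeying~\eqref{eq:bound}, which start at distance $r_j\to0$ from the origin and have length at most $r_j/2$. After rescaling, they subconverge to a point, or in $C^1$ to an arc. On this arc~\eqref{eq:du} holds for $\bar u$, with $\omega=\pm2\theta+c$. The scalar product with $a$ gives $(\pm2\theta+c)\,\ut^\perp\cdot a=c'\,\ut\cdot a$ for some constant $c'$. This equation has only isolated solutions, so the limit arc is straight.

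Hence, given $\e>0$, we can choose $r_0$ so that such lines in $\overline B_{2r_0}$ turn by at most $\e$ within length $|\gamma(s)|/2$ of any of their points $\gamma(s)$. Let $\phi(s)\in[0,\pi]$ be the angle between $\tau(s)$ and $\gamma(s)$. If $\e$ is small, there is a universal $c\in(0,1)$ such that $\phi(s)\le3\pi/4$ implies
\begin{equation}\label{eq:out}
|\gamma(s')|\ge c\big(|\gamma(s)|+s'-s\big)\ \text{ for }s'\ge s,\qquad
\phi(s')<\pi/4\ \text{ for }s'\ge s+3|\gamma(s)|.
\end{equation}
Indeed, over the length $3|\gamma(s)|$ the line is $C^1$-close to its tangent half-line, along which $\phi$ is nonincreasing. At the end of this step $|\gamma|$ has at least doubled and $\phi<\pi/5$, and we iterate.

We apply~\eqref{eq:out} from the midpoint of a line, in a suitable direction. It shows that the lines have length at most $4r_0/c$. A decomposition of $\chi T^\pm$, with $l$ large enough in Appendix~\ref{app:smirnov}, therefore reduces to its open part.

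Call $(x,\theta)$ \textit{oblique} if the angle between $\ut$ and $x$ lies in $[\pi/4,3\pi/4]$, and consider only $r/c<|x|<r_0/2$. If $(x,\theta)$ is not oblique, then $R(x,\theta)$ is. By~\eqref{eq:out}, a line issued from $R(x,\theta)$ avoids $\overline B_r$, so it can leave $A$ only through $\{|x|=r_0\}$. Proposition~\ref{prop:noend} then gives $|\kappa^\pm|\le2/r_0$ at almost all non-oblique points.

If a line has an oblique point $(x,\theta)$, we use~\eqref{eq:out} in both directions. All its oblique points lie within length $3|x|$ of $x$, and its curvature is at most $1/(c|x|)$. So they carry total curvature at most $6/c$. The line avoids $\overline B_r$ and cannot have both ends in $A$, hence it has an end in $\{|x|\ge r_0\}$. By~\eqref{eq:ends}, the oblique points contribute at most $CM(2r_0)/r_0$ to $\int|\kappa^\pm|\,d\rho^\pm$. Letting $r\to0$ settles the second case.

\smallskip

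Thus $T^\pm$, $\Div T^\pm$ and $G$ have finite mass over $U$. We test $\Div\sigma^\pm=G$ with a fixed localization of $x/\sqrt{|x|^2+r^2}$. This is allowed because the field vanishes at $0$ and $\sigma$ has no atom. The gradient of $x/\sqrt{|x|^2+r^2}$ is nonnegative, and at least $I/(3r)$ on $\overline B_r$. Hence $M(r)\le Cr$. Cutting off near the points of $\spt F$, we conclude that $T^\pm$, extended by zero, have finite measures as divergences in $\R^2\times\Sp^1$. Their decompositions are the measures $\bar\mu^\pm$.\qed

\appendix

\section{Approximation by finite webs}\label{app:webs}

Let $S$ and $G$ be as in Proposition~\ref{prop:lift}. By diagonalization, $S=\Pi_\#(\ut\otimes\ut\,\rho)$ for a finite measure $\rho\ge0$. We first cut $\rho$ off outside a large ball and mollify it in $x$. On any given compact subset of $U$, the divergence of the resulting stress is a mollification of $G$.

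With the mollifier fixed, we replace each $\theta$ by the nearest element of a fine finite set of rational directions. This changes the stress arbitrarily little in $C^1$, and gives
\[
\tilde S=\sum_ka_k(x)\,\xi_k\otimes\xi_k,\qquad\xi_k\in\mathbb Z^2,\quad0\le a_k\in C_c^\infty .
\]
For $x\in h\mathbb Z^2$, we put the force $h|\xi_k|a_k(x)$ on the segment $[x,x+h\xi_k]$. As $h\to0$ these webs converge to $\tilde S$, with their masses. Their divergence at the node $x$ is
\[
\sum_kh\,\xi_k\big(a_k(x)-a_k(x-h\xi_k)\big)=h^2\Div\tilde S(x)+O(h^3).
\]
A diagonal argument yields the sequence $S_j$.

\section{Smirnov's decomposition}\label{app:smirnov}

We use Theorems A and C of~\cite{Smirnov} in the following form. Let $T$ be a finite vector measure on $\R^d$ whose divergence is a finite measure, and let $l>0$. There are finite measures $\lambda,\lambda_0\ge0$ on Lipschitz curves $\Gamma$ of finite length, parameterized by arclength, such that
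\[
T=\int\Gamma_\#(\dot\Gamma\,ds)\,d(\lambda+\lambda_0),\qquad|T|=\int\Gamma_\#(ds)\,d(\lambda+\lambda_0).
\]
The curves of $\lambda_0$ have length $l$. The initial and final points of the curves of $\lambda$ have laws $(\Div T)_+$ and $(\Div T)_-$.

We call $\lambda+\lambda_0$ a \textit{decomposition} of $T$, and $\lambda$ its \textit{open part}. The two identities imply that almost every curve lies in $\spt T$ and satisfies $\dot\Gamma=(T/|T|)(\Gamma)$ almost everywhere. In particular there is no cancellation in any component of $T$. Fields on $\R^2\times\Sp^1$ are covered by viewing them as tangent fields on a submanifold of $\R^4$.

\end{document}
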